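\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumerate,microtype,hyperref}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\Hbar}{{\overline{H}}}
\newcommand{\Vbar}{{\overline{V}}}
\newcommand{\pihat}{{\widehat{\pi}}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\lie}{\mathfrak{g}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\geom}{\mathrm{geom}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
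\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tw}{tw}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The Hurwitz bound is attained over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hurwitz proved in 1893 that a curve of genus $g \ge 2$ in characteristic $0$ has at most $84(g-1)$ automorphisms.
We prove that for infinitely many $g$, some curve of genus $g$ over $\Q$ has $84(g-1)$ automorphisms defined over $\Q$.
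More generally, we prove that Fenchel's conjecture holds over every field $k$ of characteristic $0$: any hyperbolic choice of branch points and ramification indices defined over $k$ is realized by a regular Galois extension of $k(t)$.
The Galois groups are simple groups $\PSp_{2m}(\F_{p^2})$.
They come from the homology of a curve with one moving puncture, with coefficients in a Heisenberg local system.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Automorphisms of curves over \texorpdfstring{$\Q$}{Q}}

Curves in this paper are smooth, projective, and geometrically connected.
In characteristic $0$, a curve of genus $g \ge 2$ has at most $84(g-1)$ automorphisms \cite{Hurwitz}.
The complex curves attaining the bound are called \defi{Hurwitz curves}, and there are infinitely many of them \cite{Macbeath}.
Each can be defined, together with its automorphisms, over some number field.
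The problem we consider is whether that field can be $\Q$, that is, whether Hurwitz's bound is sharp for curves over $\Q$.
We know of no earlier example.
We prove that there are infinitely many.

\begin{theorem}
\label{T:Hurwitz}
For infinitely many $g \ge 2$, there is a curve of genus $g$ over $\Q$ with $84(g-1)$ automorphisms defined over $\Q$.
\end{theorem}

\subsection{Galois covers with prescribed ramification}

Let $k$ be a field of characteristic $0$, and let $G$ be a finite group.
By a \defi{$G$-cover} of $\PP^1_k$ we mean a curve $Z$ over $k$ with a faithful action of $G$ by $k$-automorphisms and an identification $Z/G = \PP^1_k$.
In terms of fields, $k(Z)$ is a Galois extension of $k(t)$ with group $G$ that is regular over $k$.

A \defi{ramification datum} over $k$ is a $\Gal(\kbar/k)$-invariant function $e \colon \PP^1(\kbar) \to \Z_{\ge 1}$ that equals $1$ outside a finite set.
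Its \defi{signature} is the multiset of its values greater than $1$.
The datum and its signature are \defi{hyperbolic} if
\[
   \sum_{P \in \PP^1(\kbar)} \left(1 - \frac{1}{e(P)}\right) > 2.
\]
A cover has \defi{ramification $e$} if, for every $P$, all geometric points above $P$ have ramification index exactly $e(P)$.

Over $\kbar$, every hyperbolic datum is the ramification of a $G$-cover for some $G$.
This is Fenchel's conjecture, proved by Bundgaard, Nielsen, and Fox \cite{BN,Fox}; it also follows from Selberg's lemma.
We prove that it holds over $k$ itself.

\begin{theorem}
\label{T:main}
Let $e$ be a hyperbolic ramification datum over a field $k$ of characteristic $0$.
There is an integer $m \ge 2$ such that, for all but finitely many primes $p \equiv \pm 2 \pmod 5$, there is a $\PSp_{2m}(\F_{p^2})$-cover of $\PP^1_k$ with ramification $e$.
\end{theorem}

To deduce Theorem~\ref{T:Hurwitz}, take $k=\Q$ and the indices $2,3,7$ at $0,1,\infty$.
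The Riemann--Hurwitz formula gives $2g-2 = |G|/42$, and $|G|$ tends to infinity with $p$.

\subsection{Previous work}

The standard source of $G$-covers of $\PP^1_\Q$ with three branch points is the rigidity method \cite{MM}.
It needs a rigid triple of conjugacy classes satisfying a rationality condition, and it gives no procedure for finding one with prescribed orders.

The following is known about fields of definition of Hurwitz curves.
\begin{itemize}
\item The Klein quartic has a model over $\Q$, but a field over which its $168$ automorphisms are defined must contain $\sqrt{-7}$; see \cite{Elkies}.
\item Streit \cite{Streit} and Clark and Voight \cite{CV} determined fields of definition for the Hurwitz curves with group $\PSL_2(\F_q)$.
None of these curves has all its automorphisms defined over $\Q$, because the branch cycle argument would force an element of order $7$ to be conjugate to all its nontrivial powers.
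\item Buonerba \cite[\S\S11, 13]{Buonerba} recently constructed a tower of Hurwitz curves having models over $\Q$, and a second tower whose automorphisms are all defined over one infinite solvable extension of $\Q$.
\end{itemize}
Infinite towers of geometrically connected \'etale Galois covers over a fixed ground field have been built over specially chosen curves of higher genus \cite{FKV,DF}.
Keller and Pagano \cite{KP}, and independently Chenal (see \cite[\S1.2]{KP}), obtain such towers over $\Q$ with $2$-groups as Galois groups.
The group of a Hurwitz curve is perfect, so a different source of covers is needed here.

Our proof uses several existing ideas.
Moving a branch point along a curve is the construction of Kodaira \cite{Kodaira} and Parshin \cite{Parshin}.
Finite Heisenberg groups were used in that construction by Causin and Polizzi \cite{CP}, and mapping class group actions on homology with Heisenberg coefficients were studied by Blanchet, Palmer, and Shaukat \cite{BPS}.
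Galois realizations were obtained from the variation of twisted cohomology in \cite{Voelklein,DW}, and Roberts \cite{Roberts} used moduli problems to produce Belyi maps that are defined over $\Q$ without being rigid.
Funar and Lochak \cite{FL} combined normality of the point-pushing subgroup with strong approximation to obtain characteristic simple quotients of surface groups.
Mestre \cite{Mestre} used inert primes of $\Q(\sqrt5)$ to make the cyclotomic character a square.

We also need a Zariski density theorem.
Related theorems appear in \cite{Looijenga,GLLM,LLS}.
The closest one, due to Landesman, Litt, and Sawin \cite{LLS}, requires the genus $g$ to be large compared with the rank of the local system.
Our local systems have rank at least $2^g$, so we give a direct proof.

\subsection{Outline of the proof}

\begin{enumerate}[\upshape 1.]
\item Over $\kbar$, choose a cover $Y \to \PP^1$ with ramification $e$ such that $\kbar(Y)$ is Galois over $k(t)$.
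The absolute Galois group $\GG$ of $k(t)$ acts on $Y$ punctured at its generic point.

\item After $Y$ is replaced by an \'etale cover, it has odd genus and a canonical even theta characteristic.
This determines a $\GG$-stable local system $\calW$ on the punctured curve, with monodromy $-1$ around the puncture.

\item The group $\GG$ acts projectively on the homology of $\calW$ modulo a prime $\ell$.
A calculation with Dehn twists shows that the geometric image contains the projective symplectic group.
The Lefschetz formula shows that the ramification is exactly $e$.

\item This does not yet give a regular extension, because $\GG$ scales the symplectic form by elements of $\F_\ell^\times$ that need not be squares.
It does give a second $\GG$-stable local system on a further cover of $Y$, with character field $\Q(\sqrt5)$.

\item We repeat Step~3 with the tensor product of this local system and the Heisenberg local system of the new curve, modulo a prime $p$ inert in $\Q(\sqrt5)$.
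The scaling factors lie in $\F_p^\times$, so they are squares in $\F_{p^2}$.
Hence the arithmetic and geometric images agree.
\end{enumerate}

Section~\ref{S:topology} contains the topology, and Section~\ref{S:arithmetic} the arithmetic.

\subsection{Consequences}

\begin{corollary}
There is an infinite tower $\cdots \to Z_2 \to Z_1$ of nontrivial \'etale Galois covers of curves over $\Q$ in which every $Z_n$ is a Hurwitz curve with all automorphisms defined over $\Q$.
\end{corollary}

\begin{proof}
Take composita of the extensions of $\Q(t)$ given by Theorem~\ref{T:main} for the indices $2,3,7$ and different primes $p$.
Their groups are simple and pairwise non-isomorphic, so the composita are regular.
The indices remain $2,3,7$ by Abhyankar's lemma.
\end{proof}

We can also list all signatures that occur over $\Q$.

\begin{corollary}
A nonempty signature is that of a $G$-cover of $\PP^1_\Q$ for some $G$ if and only if it is hyperbolic or is one of
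\[
  (n,n), \quad (2,2,n), \quad (2,3,3), \quad (2,3,4), \quad (2,2,2,2), \qquad \text{with } n \in \{2,3,4,6\}.
\]
\end{corollary}

\begin{proof}
Theorem~\ref{T:main} handles the hyperbolic signatures.
In the remaining cases, the cover $Z$ has genus $0$ or $1$.
Let $\gamma$ generate an inertia group of order $n \ge 2$.

In genus $0$, the signatures possible over $\C$ are $(n,n)$, $(2,2,n)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$.
The trace of $\gamma$ on the $\Q$-space of global vector fields is $1+\zeta+\zeta^{-1}$ for a primitive $n$th root of unity $\zeta$, so $n \in \{2,3,4,6\}$.
In genus $1$, the automorphism $\gamma$ acts on the $\Q$-line of differentials by a primitive $n$th root of unity.
So $n=2$, and the signature is $(2,2,2,2)$.

Conversely, $\PGL_2(\Q)$ contains a dihedral group of order $2n$ for $n \in \{2,3,4,6\}$, which gives $(n,n)$ and $(2,2,n)$.
The groups $A_4$ and $S_4$ act on the conic $x^2+y^2+z^2=0$, and each quotient is $\PP^1_\Q$ because its unique branch point of index $2$ is rational.
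Finally, $y^2=t^4+1$ has signature $(2,2,2,2)$.
\end{proof}

\begin{corollary}
In Theorem~\textup{\ref{T:main}}, the integer $m$ and the set of excluded primes can be chosen to depend only on the signature of $e$.
\end{corollary}

\begin{proof}
Let $\calU$ be the smooth irreducible $\Q$-variety parameterizing ramification data of the given signature.
Apply Theorem~\ref{T:main} to the generic datum, over $\Q(\calU)$, and let $G$ be one of the resulting groups.
The Hurwitz scheme $\calH$ of $G$-covers of this signature is finite \'etale over $\calU$.
It has a rational section, and hence a section, since $\calU$ is normal.
Since $G$ has trivial center, each $k$-point of $\calH$ comes from a $G$-cover of $\PP^1_k$ \cite[Corollary~1]{FV}.
\end{proof}

\section{Twisted homology of a punctured surface}
\label{S:topology}

\subsection{Admissible local systems}

Let $\Sigma$ be a closed oriented surface of genus $g$.
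Fix $y \in \Sigma$, and put $S = \Sigma - \{y\}$ and $\pi = \pi_1(S,x)$.
Let $z \in \pi$ be a simple loop around $y$.
A \defi{handle} in $S$ is a compact subsurface of genus $1$ with one boundary circle.

Let $E$ be a totally real number field.
Let $\calV$ be a local system of $E$-vector spaces of rank $r \ge 1$ on $S$, with fiber $V$ at $x$ and monodromy $v \colon \pi \to \GL(V)$.
Call $\calV$ \defi{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] The group $v(\pi)$ is finite and spans $\End_E(V)$ as a vector space over $\Q$.
\item[(A2)] We have $v(z)=-1$.
\item[(A3)] There are six disjoint handles $T_1,\ldots,T_6 \subset S$ such that the monodromy along each $\partial T_i$ is $-1$.
\end{enumerate}
For the rest of Section~\ref{S:topology}, fix an admissible $\calV$.
Note that $g \ge 6$.

By averaging, $\calV$ has a flat symmetric bilinear form $(\,,)$ that is positive definite at every real place of $E$.
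By (A1), every flat bilinear form is a multiple of it.
Put
\[
   H = H_1(S,\calV).
\]
A circle with monodromy $-1$ has no twisted homology.
Thus, by (A2), ordinary and Borel--Moore homology of $S$ with coefficients in $\calV$ agree, and vanish outside degree $1$.
It follows that $\dim_E H = (2g-1)r$, that the intersection form $\langle\,,\rangle$ on $H$ is nondegenerate and alternating, and that Poincar\'e duality identifies $H$ with $H^1(\pi,V)$.

Let $\Mod(S)$ be the mapping class group, and let $\Mod_\calV$ be the stabilizer of the isomorphism class of $\calV$.
A diffeomorphism representing an element of $\Mod_\calV$ lifts to $\calV$.
The lift is unique up to $E^\times$, and it multiplies $(\,,)$ by a scalar.
So we obtain a homomorphism
\[
   \rho \colon \Mod_\calV \to \PGSp(H).
\]

\subsection{Dehn twists}

Call an oriented simple closed curve $\delta \subset S$ \defi{split} if $\calV$ has trivial monodromy along it.
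For split $\delta$, let $V_\delta$ be the $r$-dimensional space of flat sections along $\delta$.
Let $i_\delta \colon V_\delta \to H$ send $s$ to the class of the cycle $\delta \otimes s$, and let $L_\delta$ be its image.
Define $i_\delta^* \colon H \to V_\delta$ and $N_\delta \in \mathfrak{sp}(H)$ by
\[
   (i_\delta^* \xi, s) = \langle \xi, i_\delta s \rangle, \qquad N_\delta = i_\delta i_\delta^*.
\]
We write $u^t$ for the adjoint of $u$ with respect to $(\,,)$.

If $\delta$ and $\varepsilon$ are transverse split curves, then $i_\delta^* i_\varepsilon$ is the signed sum, over the points of $\delta \cap \varepsilon$, of the isometries $V_\varepsilon \to V_\delta$ given by evaluation at those points.
Moreover, $i_\varepsilon^* i_\delta = -(i_\delta^* i_\varepsilon)^t$.
Pushing $\delta$ off itself gives $i_\delta^* i_\delta = 0$, so $N_\delta^2=0$.
The Dehn twist $\tw_\delta$ has a lift to $\calV$ that is the identity outside an annulus around $\delta$.
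This lift adds a copy of $\delta$ to a cycle at each crossing, so it acts on $H$ as $1 \pm N_\delta$.
The sign depends on conventions and will not matter.

We now construct a supply of split curves.
Let $T_0 = D_0$ be a small punctured disk around $y$.
For $a=1,2,3$, join $T_{2a-1}$ to $T_{2a}$ by an arc, and let $D_a$ be a closed regular neighborhood of the union.
Arrange that $D_0,\ldots,D_3$ are disjoint and do not contain $x$.
For $a \ne 0$, the curve $\partial D_a$ is split, since it bounds a pair of pants together with two circles of monodromy $-1$.
Write $V_a, i_a, L_a, N_a$ for the objects attached to it.

Fix a point $o_a \in \partial D_a$ for each $a$.
For $a \ne 0$, also fix an embedded arc in $D_a$ from $o_a$ to $\partial T_{2a}$.
For distinct $a,b \in \{0,1,2,3\}$, an \defi{$(a,b)$-arc} is an embedded arc $\alpha$ joining $o_a$ and $o_b$ whose interior avoids $D_a \cup D_b$.
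It may pass through the other two subsurfaces.
Prolong $\alpha$ by the fixed arcs so that it joins $T_{2a}$ to $T_{2b}$, and let $\varepsilon(\alpha)$ be the boundary of a thin regular neighborhood of the union of $T_{2a}$, $T_{2b}$, and the prolonged arc.
This curve is split for the same reason as $\partial D_a$.

\begin{lemma}
\label{L:crossing}
Let $\alpha$ be an $(a,b)$-arc with $a \ne 0$, and let $\varepsilon = \varepsilon(\alpha)$.
\begin{enumerate}[\upshape (i)]
\item The map $i_\varepsilon^* i_a$ is invertible, and $i_a^* N_\varepsilon i_a = -4$.
\item If $b \ne 0$, then $i_a^* N_\varepsilon i_b = \pm 4 \tau_\alpha$, where $\tau_\alpha \colon V_b \to V_a$ is parallel transport along $\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $\varepsilon$ crosses $\partial D_a$ twice, on the two sides of $o_a$, with opposite signs.
The part of $\varepsilon$ inside $D_a$ and the short arc of $\partial D_a$ between the crossings form a loop homotopic to $\partial T_{2a}$.
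This loop has monodromy $-1$, so the two crossings contribute equally.
Thus $i_a^* i_\varepsilon$ is $\pm 2$ times the isometry given by evaluation at one crossing.
The same holds at $o_b$ if $b \neq 0$.
Both claims now follow from $i_\varepsilon^* i_\delta = -(i_\delta^* i_\varepsilon)^t$.
\end{proof}

\begin{lemma}
\label{L:arcs}
Let $a \ne 0$ and $b \ne a$.
Let $\calA$ be a flat bundle of vector spaces or affine spaces on $S$ with trivial monodromy along $\partial D_a$.
Let $\beta$ be any path from $o_b$ to $o_a$ avoiding the interiors of $D_a$ and $D_b$.
Then parallel transport in $\calA$ along $\beta$ equals parallel transport along some $(a,b)$-arc.
\end{lemma}

\begin{proof}
Remove the interiors of $D_a$ and $D_b$, and collapse $\partial D_a$ to a point $o$.
The bundle $\calA$ descends to the resulting surface.
There $\beta$ is homotopic to an embedded arc $\alpha_0$ from $o_b$ to $o$, followed by a loop $\lambda$ based at $o$.
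The isotopy that drags $o$ around $\lambda$ carries $\alpha_0$ to an embedded arc homotopic to $\beta$.
Undo the collapse, and slide the end of this arc along $\partial D_a$ to $o_a$.
\end{proof}

\subsection{Zariski density}

\begin{proposition}
\label{P:Lie}
The Lie algebra $\lie$ generated over $\Q$ by the operators $N_\delta$, for $\delta$ split, is all of $\mathfrak{sp}(H)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Operators of rank one.}
Identify $V_1,V_2,V_3$ with $V$ using paths from $x$ that avoid the interiors of all the $D_a$.
For distinct $a,b \in \{1,2,3\}$ and $u \in \End_E(V)$, put
\[
   X_{ab}(u) = i_a u\, i_b^* + i_b u^t i_a^*, \qquad J_{ab} = \{ u : X_{ab}(u) \in \lie \}.
\]
Each $J_{ab}$ is a $\Q$-subspace.
We have $i_a^* i_b = 0$ for all $a,b \in \{1,2,3\}$.
Hence any two operators $A,B$ of the form $N_a$ or $X_{ab}(u)$ satisfy $AB=BA=0$, so
\begin{equation}
\label{E:bracket}
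   [A,[B,N]] = -(ANB+BNA) \qquad \text{for all } N \in \End_E(H).
\end{equation}

Apply \eqref{E:bracket} with $A=N_a$, $B=N_b$, and $N=N_{\varepsilon(\alpha)}$ for an $(a,b)$-arc $\alpha$.
By Lemma~\ref{L:crossing}(ii), the result is $\pm 4 X_{ab}(\tau_\alpha)$.
By Lemma~\ref{L:arcs}, $J_{ab}$ therefore contains the monodromy of every loop at $x$ that avoids $D_a \cup D_b$.
In particular, $1 \in J_{ab}$.

Now let $\{a,b,c\}=\{1,2,3\}$.
Choose a $(b,0)$-arc $\alpha$ that avoids $D_a \cup D_c$, and let $N=N_{\varepsilon(\alpha)}$.
Then $i_b^* N i_b=-4$, while $Ni_a$, $Ni_c$, $i_a^*N$, $i_c^*N$ are all $0$.
So \eqref{E:bracket} gives
\begin{align}
   [X_{ab}(u),[X_{bc}(u'),N]] &= 4X_{ac}(uu'), \label{E:product}\\
   [X_{ab}(u),[X_{ab}(1),N]] &= 4\, i_a (u+u^t)\, i_a^*. \label{E:symmetric}
\end{align}
By \eqref{E:product}, $J_{ab}J_{bc} \subseteq J_{ac}$.
Since all six spaces contain $1$, they coincide and form a $\Q$-algebra $J$.
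By van Kampen's theorem, $\pi$ is generated by loops each of which avoids two of $D_1,D_2,D_3$.
Thus $v(\pi) \subseteq J$, and (A1) gives $J=\End_E(V)$.

For $h \in H$, define $R_h \in \mathfrak{sp}(H)$ by $R_h(\xi) = \langle \xi,h \rangle h$.
Call an $E$-subspace $M \subseteq H$ \defi{good} if $E R_h \subseteq \lie$ for all $h \in M$.
For $s \in V$ and $\lambda \in E$, the operator $u = \lambda(\,\cdot\,,s)s$ is self-adjoint, and $i_1 u\, i_1^* = \lambda R_{i_1 s}$.
Hence $L_1$ is good, by \eqref{E:symmetric}.
Let $M$ be a maximal good subspace containing $L_1$.
\smallskip

\emph{Step 2: $N_\delta M \subseteq M$ for every split $\delta$.}
This step follows the argument in \cite[5.11]{Deligne}.
Let $h \in M$ with $N_\delta h \ne 0$, and put $h' = (1+N_\delta)h$.
Then $\langle h,h' \rangle = (i_\delta^* h, i_\delta^* h) \ne 0$ by definiteness.
Conjugation by $1+N_\delta = \exp N_\delta$ preserves $\lie$, so $ER_{h'} \subseteq \lie$.
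For $f \in M$ and $\lambda \in E$, we have
\[
   [\lambda R_f,R_{h'}] = -\lambda \langle f,h' \rangle R_{f,h'}, \qquad \text{where } R_{f,h'}(\xi) = \langle \xi,h' \rangle f + \langle \xi,f \rangle h'.
\]
The vectors $f \in M$ with $\langle f,h' \rangle \ne 0$ span $M$, so $E R_{f,h'} \subseteq \lie$ for all $f \in M$.
Since $R_{f+\lambda h'} = R_f + \lambda R_{f,h'} + \lambda^2 R_{h'}$, the space $M+Eh'$ is good.
By maximality, $h' \in M$, so $N_\delta h \in M$.
\smallskip

\emph{Step 3: $M=H$.}
Let $\xi \in M^\perp$.
As a class in $H^1(\pi,V)$, it defines a flat bundle $\calA$ of affine spaces with linear part $\calV$.
For split $\delta$, the monodromy of $\calA$ along $\delta$ is a translation, which is trivial if and only if $\xi \perp L_\delta$.
Along each $\partial T_i$, the monodromy of $\calA$ is a point reflection, so $\calA$ has a unique flat section $s_i$ there.

Suppose that $L_a \subseteq M$ for some $a \ne 0$.
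Then $\calA$ has trivial monodromy along $\partial D_a$.
For every $(a,0)$-arc $\alpha$, Lemma~\ref{L:crossing}(i) and Step~2 give $L_{\varepsilon(\alpha)} = N_{\varepsilon(\alpha)} L_a \subseteq M$.
So the monodromy of $\calA$ along $\varepsilon(\alpha)$ is trivial too.
It is a product of two point reflections, so their centers agree: transport along the prolonged arc carries $s_0$ to $s_{2a}$.
Thus the transport of $s_0$ to $o_a$ is the same for all $(a,0)$-arcs.
By Lemma~\ref{L:arcs}, it is the same for all paths avoiding the interiors of $D_0$ and $D_a$.
Hence $s_0$ extends to a flat section over the complement of the interior of $D_a$.

This applies to $a=1$, and it shows that $\xi \perp L_2$.
Since $\xi \in M^\perp$ was arbitrary, $L_2 \subseteq M$, so it applies to $a=2$ as well.
Loops avoiding $D_1$ and loops avoiding $D_2$ together generate $\pi_1(S,o_0)$.
So $s_0$ extends to all of $S$, which means that $\xi=0$.

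Thus $H$ is good.
The operators $R_h$ span $\mathfrak{sp}(H)$ over $E$, so $\lie = \mathfrak{sp}(H)$.
\end{proof}

Dragging $y$ around loops in $\Sigma$ defines the \defi{point-pushing subgroup} $\Pi \simeq \pi_1(\Sigma)$, which is normal in $\Mod(S)$; see \cite[\S4.2]{FM}.

\begin{proposition}
\label{P:dense}
If $\Pi \subseteq \Mod_\calV$, then $\rho(\Pi)$ is Zariski dense in $\Res_{E/\Q} \PGSp(H)$.
\end{proposition}

\begin{proof}
The Lie algebra of the Zariski closure of $\rho(\Mod_\calV)$ contains every $N_\delta$.
So $\rho(\Mod_\calV)$ is dense, by Proposition~\ref{P:Lie}.
The closure of $\rho(\Pi)$ is then a normal $\Q$-subgroup of an adjoint $\Q$-simple group.
It remains to show that $\rho(\Pi) \ne 1$.

Let $\varepsilon = \varepsilon(\alpha)$ for a $(1,0)$-arc $\alpha$.
The curves $\varepsilon$ and $\partial T_2$ bound an annulus in $\Sigma$ containing $y$, so $\tw_\varepsilon \tw_{\partial T_2}^{-1} \in \Pi$.
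The map $\tw_{\partial T_2}^2$ has a lift to $\calV$ that is the identity outside an annulus around $\partial T_2$.
This lift acts trivially on $H$, because the Mayer--Vietoris sequence shows that $H$ is spanned by cycles avoiding that annulus.
Hence $\rho(\Pi)$ contains the class of the unipotent operator $1 \pm 2N_\varepsilon$, and $N_\varepsilon \ne 0$ by Lemma~\ref{L:crossing}(i).
\end{proof}

\subsection{Periodic maps}

\begin{lemma}
\label{L:periodic}
Let $f$ be an orientation-preserving diffeomorphism of $\Sigma$ of prime order $n$ that fixes $y$ and represents an element of $\Mod_\calV$.
If $\rho(f)=1$, then $n=2$ and $\Sigma/\langle f \rangle$ is a sphere.
\end{lemma}

\begin{proof}
Embed $E$ in $\R$, and scale a lift of $f$ so that it is an isometry of $\calV \otimes_E \R$.
It acts on $H \otimes_E \R$ as a symplectic scalar, so its trace is $\pm(2g-1)r$.

Let $\nu$ be the number of fixed points of $f$ on $\Sigma$.
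Lift a triangulation of $\Sigma/\langle f \rangle$ that has the branch points among its vertices.
The open cells other than $y$ give a complex computing Borel--Moore homology, and the only ones mapped to themselves are $\nu-1$ vertices.
The Lefschetz trace formula gives $(2g-1)r \le (\nu-1)r$, so $\nu \ge 2g$.
If $g'$ is the genus of the quotient, then
\[
   2g-2 = n(2g'-2) + \nu(n-1) \ge n(2g'-2) + 2g(n-1).
\]
For $n \ge 3$, this gives $g \le (n-1)/(n-2) \le 2$, which is false.
For $n=2$, it gives $g'=0$.
\end{proof}

\subsection{Reduction modulo \texorpdfstring{$p$}{p}}
\label{S:reduction}

Let $\calO$ be the ring of integers of $E$, and fix a $\pi$-stable $\calO$-lattice $\Lambda \subset V$.
Let $p$ be an odd prime that is inert in $E$; for $E=\Q$, every prime counts as inert.
Put
\[
   \F = \calO/p\calO, \qquad \Vbar = \Lambda/p\Lambda, \qquad \Hbar = H^1(\pi,\Vbar).
\]
Take $p$ large enough that $(\,,)$ is perfect on $\Lambda_{(p)}$ and that $\Vbar$ is absolutely irreducible.
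By (A2), each class in $H^1(\pi,\Lambda_{(p)})$ has a unique representing cocycle that vanishes at $z$.
So this module is the kernel of a surjection $\Lambda_{(p)}^{2g} \to \Lambda_{(p)}$, and it is a lattice in $H$ with reduction $\Hbar$.
The form on $\Hbar$ is nondegenerate by Poincar\'e duality.

Since $\Vbar$ is irreducible, the only $\pi$-stable $\calO_{(p)}$-lattices in $V$ are the $p^j \Lambda_{(p)}$.
Thus any element of $\GL(V)$ normalizing $v(\pi)$ preserves $\Lambda_{(p)}$ after multiplication by a power of $p$.
Therefore $\rho$ has a reduction $\bar\rho \colon \Mod_\calV \to \PGSp(\Hbar)$.

\begin{corollary}
\label{C:mod p}
If $\Pi \subseteq \Mod_\calV$, then $\bar\rho(\Pi) \supseteq \PSp(\Hbar)$ for all sufficiently large inert $p$.
\end{corollary}

\begin{proof}
We use the strong approximation theorem of Weisfeiler \cite{Weisfeiler} and Nori \cite[\S5]{Nori}: if $\mathbf{G}$ is a simply connected semisimple group over $\Q$, then a finitely generated Zariski dense subgroup of $\mathbf{G}(\Q)$ maps onto $\mathbf{G}(\F_p)$ for all but finitely many $p$.

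The quotient of $\PGSp(H)$ by the image of $\Sp(H)$ is $E^\times/E^{\times 2}$, in which the finitely generated group $\rho(\Pi)$ has finite image.
So the preimage of $\rho(\Pi)$ in $\Sp(H)$ is finitely generated, and it is Zariski dense in $\mathbf{G} = \Res_{E/\Q}\Sp(H)$ by Proposition~\ref{P:dense}.
For large inert $p$, we have $\mathbf{G}(\F_p) = \Sp(\Hbar)$.
\end{proof}

\section{Construction of the covers}
\label{S:arithmetic}

\subsection{A tower of curves}

Let $k$ and $e$ be as in Theorem~\ref{T:main}.
The datum $e$ is defined over a finitely generated subfield of $k$, and $G$-covers are preserved by base change.
So we may assume that $k \subseteq \kbar \subseteq \C$.
Let $\Omega$ be an algebraic closure of $\kbar(t)$, and put
\[
   \GG = \Gal(\Omega/k(t)), \qquad \GG^{\geom} = \Gal(\Omega/\kbar(t)).
\]

By \cite{BN,Fox}, some finite Galois extension of $\kbar(t)$ in $\Omega$ has ramification $e$.
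It has finitely many $\GG$-conjugates, each with ramification $e$.
By Abhyankar's lemma, their compositum has ramification $e$ too.
Let $Y_0$ be the corresponding curve over $\kbar$.
Its genus is at least $2$, because $e$ is hyperbolic.

For $n \ge 1$, define $Y_n$ by letting $\kbar(Y_n) \subset \Omega$ be the compositum of all unramified quadratic extensions of $\kbar(Y_{n-1})$.
Each $\kbar(Y_n)$ is Galois over $k(t)$, so $\GG$ acts on the whole tower by $\kbar$-semilinear automorphisms.
Each $Y_n \to \PP^1_{\kbar}$ has ramification $e$.

Until Section~\ref{S:proof}, fix $n \ge 1$, put $Y=Y_n$ and $\Sigma = Y(\C)$, and let $g$ be the genus of $Y$.

\begin{lemma}
\label{L:tower}
\hfill
\begin{enumerate}[\upshape (i)]
\item The genus $g$ is odd and at least $17$, and $Y$ is not hyperelliptic.
\item There is a $\GG$-invariant quadratic form $q$ on $H_1(\Sigma,\F_2)$, of Arf invariant $0$, whose associated bilinear form is the intersection form.
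\end{enumerate}
\end{lemma}

\begin{proof}
Let $g' \ge 2$ be the genus of $Y_{n-1}$, and let $f \colon Y \to Y_{n-1}$ be the covering map.

(i) We have $g-1 = 2^{2g'}(g'-1)$.
Also, $\Aut Y$ contains $(\Z/2\Z)^4$.
If $Y$ were hyperelliptic, then $\PGL_2(\C)$ would contain $(\Z/2\Z)^3$, which it does not.

(ii) Let $\theta'$ be a theta characteristic on $Y_{n-1}$.
Then $\theta = f^*\theta'$ is a theta characteristic on $Y$.
Its class does not depend on $\theta'$, because $f^*$ kills $\Pic(Y_{n-1})[2]$.
Hence its class is $\GG$-invariant.
Next,
\[
   h^0(\theta) = \sum_{\eta \in \Pic(Y_{n-1})[2]} h^0(\theta' \otimes \eta).
\]
Modulo $2$, this is the number $2^{g'-1}(2^{g'}-1)$ of odd theta characteristics on $Y_{n-1}$, so $h^0(\theta)$ is even.
By the Riemann--Mumford relation \cite{Mumford,Harris}, the function $\eta \mapsto h^0(\theta \otimes \eta) + h^0(\theta) \bmod 2$ is a quadratic form on $\Pic(Y)[2]$ with bilinear form the Weil pairing and with Arf invariant $h^0(\theta) \bmod 2$.
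Transfer it to $H_1(\Sigma,\F_2)$ by Poincar\'e duality.
\end{proof}

\subsection{A moving puncture}

Let $C = Y \times_{\kbar} \Omega$.
The inclusion $\kbar(Y) \subset \Omega$ defines a point $\mathbf{y} \in C(\Omega)$.
Let $\GG$ act on $C$ diagonally.
This action is semilinear and continuous.
It fixes $\mathbf{y}$, because multiplication $\kbar(Y) \otimes_{\kbar} \Omega \to \Omega$ is equivariant.
So $(C,\mathbf{y})$ descends to a pointed curve over $k(t)$, and we have its continuous outer Galois representation
\[
   \kappa \colon \GG \to \Out(\pihat), \qquad \text{where } \pihat = \pi_1^{\et}(C - \{\mathbf{y}\}).
\]
The projection $C \to Y$ is $\GG$-equivariant.
Hence the surjection
\begin{equation}
\label{E:fill}
   \pihat \to \pi_1^{\et}(C) \simeq \pi_1^{\et}(Y)
\end{equation}
is compatible with the outer actions of $\GG$.

We next describe $\kappa$ on $\GG^{\geom}$.
Let $B \subset \PP^1_{\kbar}$ be the open set where $e=1$, let $Y^\circ \subset Y$ be its preimage, and let $\Delta = \Gal(\kbar(Y)/\kbar(t))$.
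Then $(C,\mathbf{y})$, with its $\GG^{\geom}$-action, is the geometric generic fiber of the smooth proper family
\[
   (Y^\circ \times Y)/\Delta \longrightarrow Y^\circ/\Delta = B,
\]
with the section given by the diagonal.
Choose $y \in Y^\circ(\C)$, and define $S$, $\pi$, $z$ as in Section~\ref{S:topology}.
We apply the comparison and specialization theorems for fundamental groups \cite[XII, XIII]{SGA1}.
They identify $\pihat$ with the profinite completion of $\pi$, and an inertia group at $\mathbf{y}$ with the closure $I$ of $\langle z \rangle$.
They also show that $\kappa|_{\GG^{\geom}}$ factors through $\pi_1^{\et}(B)$, where it extends the topological monodromy
\[
   \pi_1(B(\C)) \stackrel{\mu}{\longrightarrow} \Mod(S) \longrightarrow \Out(\pihat)
\]
of the family.

A loop in $B(\C)$ lifts to a path from $y$ to $\gamma(y)$ for some $\gamma \in \Delta$.
Its image under $\mu$ is obtained by dragging $y$ along this path and then applying $\gamma^{-1}$.
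Two facts follow.
\begin{enumerate}
\item[(M1)] The subgroup $\pi_1(Y^\circ(\C))$ maps onto the point-pushing subgroup $\Pi$.
\item[(M2)] A loop around a branch point $P$ maps to the class of $d^{-1}\gamma^{-1}d$.
Here $\gamma$ generates the stabilizer of a point $y_0$ above $P$, so it has order $e(P)$, and $d$ is a diffeomorphism dragging $y$ to $y_0$.
\end{enumerate}
To see (M2), note that the lifted path is homotopic in $\Sigma$ to a path $\lambda$ from $y$ to $y_0$ followed by the reverse of $\gamma(\lambda)$.
If $d$ drags along $\lambda$, then $\gamma d \gamma^{-1}$ drags along $\gamma(\lambda)$.

Let $\calV$ be an admissible local system on $S$.
Its monodromy $v$ extends to $\pihat$.
Call $\calV$ \defi{$\GG$-stable} if, for every $\varphi \in \Aut(\pihat)$ representing an element of $\kappa(\GG)$, there is a similitude $A$ of $V$ \emph{with multiplier in $\Q^\times$} such that
\begin{equation}
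\label{E:intertwine}
   v(\varphi(\lambda)) = A\, v(\lambda) A^{-1} \qquad \text{for all } \lambda \in \pihat.
\end{equation}

\begin{proposition}
\label{P:Galois}
Let $\calV$ be admissible and $\GG$-stable.
For every sufficiently large prime $p$ inert in $E$, there is a continuous homomorphism $\rho_p \colon \GG \to \PGSp(\Hbar)$ with the following properties.
\begin{enumerate}[\upshape (a)]
\item Every element of $\rho_p(\GG)$ is represented by a similitude with multiplier in $\F_p^\times$.
\item The image of $\Gal(\Omega/\kbar(Y))$ contains $\PSp(\Hbar)$.
\item For each $P \in \PP^1(\kbar)$, the image of an inertia group at $P$ has order exactly $e(P)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\Hbar = H^1(\pihat,\Vbar)$.
Given $\sigma \in \GG$, choose $\varphi$ representing $\kappa(\sigma)$, and choose $A$ as in \eqref{E:intertwine}.
Multiply $A$ by a power of $p$ so that it preserves $\Lambda_{(p)}$.
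Its multiplier is then a rational number that is a unit at $p$.
Let $\rho_p(\sigma)$ be the projective class of the map on $\Hbar$ given on cocycles by $\xi \mapsto A \circ \xi \circ \varphi^{-1}$.
This is independent of the choices: $A$ is unique up to a scalar, and an inner automorphism $\varphi$ given by $\lambda$, paired with $A=v(\lambda)$, acts trivially on cohomology.
So $\rho_p$ is a homomorphism to $\PGL(\Hbar)$.
It is continuous, since all cocycles factor through one finite characteristic quotient of $\pihat$.
Its restriction to $\GG^{\geom}$ factors through $\pi_1^{\et}(B)$.
By stability, $\mu$ takes values in $\Mod_\calV$, and $\rho_p$ agrees with $\bar\rho \circ \mu$ on $\pi_1(B(\C))$.

(a) Since $\sigma$ fixes $\mathbf{y}$, we may choose $\varphi$ so that $\varphi(I)=I$.
Then $\varphi(z)=z^c$ for some $c \in \widehat{\Z}^\times$.
By (A2), $H^*(I,\Vbar)=0$, so $\Hbar$ is also the relative cohomology group $H^1(\pihat,I;\Vbar)$.
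Up to sign, the intersection form is the cup product
\[
   H^1(\pihat,I;\Vbar) \times H^1(\pihat,\Vbar) \longrightarrow H^2(\pihat,I;\F) \simeq \Hom(I,\F) \simeq \F.
\]
The first isomorphism holds because $\pihat$ is free and $z$ is a product of commutators.
The second is evaluation at $z$.
The automorphism $\varphi$ acts on $\Hom(I,\F)$ as $c^{-1}$.
So our map scales the form by $c^{-1}$ times the multiplier of $A$, and both factors lie in $\F_p^\times$.

(b) This follows from (M1) and Corollary~\ref{C:mod p}.

(c) If $e(P)=1$, then $P \in B$, so $\rho_p$ is unramified at $P$.
Otherwise, let $f$ be the diffeomorphism of order $e(P)$ in (M2).
Since $Y$ is not hyperelliptic, Lemma~\ref{L:periodic} shows that $\rho$ kills no power of $f$ of prime order.
So $\rho(f)$ has order $e(P)$, and so does $\bar\rho(f)$ for large $p$.
\end{proof}

\subsection{The Heisenberg local system}

Let $q$ be as in Lemma~\ref{L:tower}.
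Its Arf invariant is $0$, and $\Mod(S)$ surjects onto $\Sp_{2g}(\F_2)$.
So $\pi$ has standard free generators $a_1,b_1,\ldots,a_g,b_g$ with $z = \prod [a_i,b_i]$ and $q(a_i)=q(b_i)=0$.
Let $W = (\Q^2)^{\otimes g}$.
Define $w \colon \pi \to \GL(W)$ by letting $a_i$ and $b_i$ act on the $i$th factor as
\[
   \begin{pmatrix} 1 & 0 \\ 0 & -1 \end{pmatrix} \quad\text{and}\quad \begin{pmatrix} 0 & 1 \\ 1 & 0 \end{pmatrix},
\]
and trivially on the other factors.
The image of $w$ is a finite $2$-group, and
\begin{equation}
\label{E:Heisenberg}
   [w(\lambda),w(\lambda')] = (-1)^{\lambda \cdot \lambda'}, \qquad w(\lambda)^2 = (-1)^{q(\lambda)}
\end{equation}
for all $\lambda,\lambda' \in \pihat$, where $\lambda \cdot \lambda'$ is the intersection number modulo $2$.
Let $\calW$ be the corresponding local system.

\begin{lemma}
\label{L:Heisenberg}
The local system $\calW$ is admissible and $\GG$-stable, with $E=\Q$.
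Its monodromy along the boundary of every handle is $-1$.
\end{lemma}

\begin{proof}
The two matrices generate the algebra $\End(\Q^2)$, which gives (A1).
Since $g$ is odd, $w(z) = (-1)^g = -1$.
The boundary of a handle is the commutator of two loops crossing once, so it has monodromy $-1$.
Since $g \ge 6$, this gives (A3).

Let $\varphi$ represent an element of $\kappa(\GG)$.
It preserves $q$, by the equivariance of \eqref{E:fill}.
By \eqref{E:Heisenberg}, $w \circ \varphi$ and $w$ agree on squares.
Hence they agree on the closed subgroup generated by squares, which is the kernel of $\pihat \to H_1(\Sigma,\F_2)$.
Outside this kernel, both have trace $0$, because $w(\lambda)$ is conjugate to $-w(\lambda)$ there.
So $w \circ \varphi$ and $w$ have the same character, and some $A \in \GL(W)$ satisfies \eqref{E:intertwine}.
It is a similitude because the invariant form is unique up to scaling.
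\end{proof}

\subsection{A representation over \texorpdfstring{$\Q(\sqrt5)$}{Q(sqrt 5)}}

\begin{lemma}
\label{L:U}
Let $\ell \equiv 1 \pmod 5$ be prime, let $d \ge 2$, and let $E=\Q(\sqrt5)$.
There is a representation of $\PGSp_{2d}(\F_\ell)$ on a nonzero $E$-vector space $U$ such that the image of $\PSp_{2d}(\F_\ell)$ spans $\End_E(U)$ over $\Q$.
\end{lemma}

\begin{proof}
We descend a degenerate principal series representation.
Let $K=\Q(\zeta_5)$, and let $\omega$ be the symplectic form on $\F_\ell^{2d}$.
Let $\chi \colon \F_\ell^\times \to K^\times$ have order $5$, and set $\chi(0)=0$.
Let $I_\chi$ be the space of functions $f \colon \F_\ell^{2d} - \{0\} \to K$ such that $f(ax)=\chi(a)f(x)$ for all $a \in \F_\ell^\times$.
A similitude $\gamma$ with multiplier $\nu$ acts by
\[
   (\gamma f)(x) = \chi(\nu)^3 f(\gamma^{-1}x).
\]
A scalar $a$ acts as $\chi(a)^{6-1}=1$, so this is a representation of $\PGSp_{2d}(\F_\ell)$.

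Let $j \in \{1,2\}$.
A linear map $I_\chi \to I_{\chi^j}$ sends $f$ to $x \mapsto \sum_{[x']} \Phi(x,x')f(x')$, where the sum is over lines and the kernel $\Phi$ satisfies $\Phi(ax,bx') = \chi(a)^j \chi(b)^{-1} \Phi(x,x')$.
The map commutes with $\Sp_{2d}(\F_\ell)$ if and only if $\Phi$ is invariant.
Witt's theorem restricts an invariant $\Phi$ as follows.
\begin{itemize}
\item If $x,x'$ are independent and orthogonal, then $(x,x')$ and $(x,bx')$ lie in one orbit, so $\Phi(x,x')=0$.
\item If $\omega(x,x') \ne 0$, then $(x,x')$ and $(ax,a^{-1}x')$ lie in one orbit.
Since $\chi^{j+1} \ne 1$, we get $\Phi(x,x')=0$.
\item All pairs $(x,x)$ lie in one orbit.
So $\Phi(x,x)$ is constant, and it is $0$ if $j=2$.
\end{itemize}
Hence, as a representation of $\PSp_{2d}(\F_\ell)$, the space $I_\chi$ is absolutely irreducible and is not isomorphic to its Galois conjugate $I_{\chi^2}$.

Define a conjugate-linear operator $\Theta$ on $I_\chi$ by
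\[
   (\Theta f)(x) = \sum_{[x']} \chi(\omega(x,x'))\, \overline{f(x')}.
\]
Substituting $\gamma x'$ for $x'$ gives $\Theta(\gamma f)(x) = \chi(\nu)^{1-3} (\Theta f)(\gamma^{-1}x)$.
Since $\chi^{-2}=\chi^3$, the operator $\Theta$ commutes with $\PGSp_{2d}(\F_\ell)$.
So $\Theta^2$ is a scalar.
Evaluating its kernel on the diagonal, and using $\chi(-1)=1$, we find
\[
   \Theta^2 = \sum_{[x']} \chi(\omega(x,x'))\, \overline{\chi(\omega(x',x))} = \ell^{2d-1}.
\]
The Jacobi sum $J = J(\chi,\chi) \in K$ satisfies $J\overline{J}=\ell$.
So $J^{1-2d}\Theta$ is a conjugate-linear involution.
Its fixed space $U$ is an $E$-representation with $U \otimes_E K = I_\chi$.

Finally, $U \otimes_\Q K \simeq I_\chi \oplus I_{\chi^2}$.
By the density theorem, the $K$-span of $\PSp_{2d}(\F_\ell)$ in the endomorphisms of this space has dimension $2(\dim_E U)^2$.
This equals $\dim_\Q \End_E(U)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
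\label{S:proof}

We apply Proposition~\ref{P:Galois} twice.
\smallskip

\emph{First application}:
Take $Y=Y_1$ and $\calV=\calW$.
For a large prime $\ell \equiv 1 \pmod 5$, which we fix, we obtain a homomorphism
\[
   \rho_\ell \colon \GG \to \PGSp_{2d}(\F_\ell)
\]
for some $d \ge 2$.
Let $G_1 = \PSp_{2d}(\F_\ell)$, a nonabelian simple subgroup of index $2$.
By Proposition~\ref{P:Galois}(c), the restriction of $\rho_\ell$ to $\Gal(\Omega/\kbar(Y_1))$ is unramified, so it factors through $\pi_1^{\et}(Y_1)$.
Its image contains $G_1$, by (b).
For each $n$, the group $\pi_1^{\et}(Y_{n+1})$ is the closed subgroup of $\pi_1^{\et}(Y_n)$ generated by squares.
Hence $\rho_\ell(\pi_1^{\et}(Y_n)) = G_1$ for every $n \ge 2$.
\smallskip

\emph{The second local system}:
Now take $Y=Y_n$, with $n \ge 2$ so large that $g \ge 6|G_1|$.
From here on, $S$, $\pihat$, $\kappa$, and $w$ refer to this curve.
Let $\psi \colon \pihat \to G_1$ be the composition of \eqref{E:fill} with $\rho_\ell$.
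It is surjective, and $\psi(z)=1$.
Let $E=\Q(\sqrt5)$, and let $U$ be as in Lemma~\ref{L:U}.
Give $U$ a totally positive definite form invariant under $\PGSp_{2d}(\F_\ell)$.
Let $\calV$ be the local system with
\[
   V = W \otimes_\Q U, \qquad v = w \otimes \psi,
\]
equipped with the tensor product form.

We check that $\calV$ is admissible.
The $2$-group $w(\pi)$ and the simple group $G_1$ have no nontrivial common quotient, so $\pi$ surjects onto $w(\pi) \times G_1$.
Hence the $\Q$-span of $v(\pi)$ is $\End_\Q(W) \otimes_\Q \End_E(U) = \End_E(V)$.
This is (A1).
Condition (A2) holds because $w(z)=-1$ and $\psi(z)=1$.

For (A3), put $h=|G_1|$, and choose six disjoint subsurfaces of $S$, each of genus $h$ with one boundary circle.
Let $R$ be one of them.
It contains a disk with $h$ holes whose inner boundary circles are independent in $H_1(R,\Z)$.
Let $\lambda_1,\ldots,\lambda_h$ be the standard loops around the holes, so that each product $\lambda_{i+1} \cdots \lambda_j$ with $i<j$ is represented by a simple closed curve.
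Two of the $h+1$ elements $\psi(\lambda_1 \cdots \lambda_j)$, for $0 \le j \le h$, are equal.
So $\psi$ kills a simple closed curve in $R$ that is nonzero in homology, and hence nonseparating.
Choose a simple closed curve in $R$ crossing it once.
A regular neighborhood of the two curves is a handle, and $\psi$ kills its boundary, which is their commutator.
By Lemma~\ref{L:Heisenberg}, the monodromy of $\calV$ along this boundary is $-1$.
This proves (A3).

We check that $\calV$ is $\GG$-stable.
Let $\varphi$ represent an element of $\kappa(\GG)$.
The outer action of $\GG$ on $\pi_1^{\et}(Y)$ is induced by conjugation on the normal subgroup $\Gal(\Omega/\kbar(Y))$, and $\rho_\ell$ is defined on all of $\GG$.
So the equivariance of \eqref{E:fill} gives $\psi \circ \varphi = \gamma \psi \gamma^{-1}$ for some $\gamma \in \PGSp_{2d}(\F_\ell)$.
This $\gamma$ acts on $U$ as an isometry.
Let $A$ be the similitude of $W$ given by Lemma~\ref{L:Heisenberg}.
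Then $A \otimes \gamma$ satisfies \eqref{E:intertwine} and has multiplier in $\Q^\times$.
\smallskip

\emph{Second application}:
Define $m$ by $2m = (2g-1)\,2^g \dim_E U$.
A prime $p \equiv \pm 2 \pmod 5$ is inert in $E$, with residue field $\F_{p^2}$.
For all large such $p$, Proposition~\ref{P:Galois} applied to $\calV$ gives
\[
   \rho_p \colon \GG \to \PGSp_{2m}(\F_{p^2}).
\]
Every element of $\F_p^\times$ is a square in $\F_{p^2}$.
So parts (b) and (a) give
\[
   \PSp_{2m}(\F_{p^2}) \subseteq \rho_p(\GG^{\geom}) \subseteq \rho_p(\GG) \subseteq \PSp_{2m}(\F_{p^2}).
\]
Thus the fixed field of $\ker \rho_p$ is a Galois extension of $k(t)$ with group $\PSp_{2m}(\F_{p^2})$, and it is regular over $k$.
By part (c), it has ramification $e$.
This proves Theorem~\ref{T:main}, and with it Theorem~\ref{T:Hurwitz}. \qed

\begin{remark}
The proof does not use that the base is $\PP^1$.
It applies to a ramification datum $e$ on any curve $X$ over $k$, provided that $2g_X - 2 + \sum_P (1-1/e(P)) > 0$.
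\end{remark}

\begin{remark}
The curves obtained are very large.
For the signature $(2,3,7)$, one may take $Y_0$ to be the Klein quartic.
Then $Y_1$ has genus $129$, and already the first application has $2d = 257 \cdot 2^{129}$.
We do not know the smallest genus in which the Hurwitz bound is attained over $\Q$.
\end{remark}

\end{document}
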